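\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theoremintro}{Theorem}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\roman{enumi}}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\tK}{\widetilde{K}}
\newcommand{\Bus}{\mathrm{Bus}}
\newcommand{\ip}[1]{\langle #1\rangle}

\title[Totally geodesic hypersurfaces without analyticity]{Finiteness of totally geodesic hypersurfaces without analyticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

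\begin{document}

\begin{abstract}
We show that a closed negatively curved manifold of dimension at least three has constant curvature if it contains infinitely many closed totally geodesic hypersurfaces, or one complete totally geodesic hypersurface that is not closed.
The metric need only be of class $C^{2,\alpha}$.
This removes the analyticity assumption from a theorem of Filip, Fisher and Lowe, and proves their two conjectures on totally geodesic submanifolds in codimension one.
\end{abstract}

\maketitle

\section{Introduction}

We prove the following rigidity theorem.

\begin{theoremintro}\label{thm:main}
Let $M$ be a closed connected manifold of dimension $n\geq 3$, with a Riemannian metric $g$ of negative sectional curvature that is smooth, or merely of class $C^{2,\alpha}$ for some $0<\alpha\le 1$.
Assume that one of the following holds:
\begin{enumerate}
\item[(a)] there are infinitely many closed totally geodesic immersed hypersurfaces in $M$;
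\item[(b)] some complete totally geodesic immersed hypersurface in $M$ is not closed.
\end{enumerate}
Then $g$ has constant curvature.
In case \textup{(a)}, the hyperbolic manifold $M$ is arithmetic.
\end{theoremintro}

\noindent Hypersurfaces are taken to be connected, and two immersions with the same image count as one hypersurface.
A hypersurface is closed if it is the image of a compact manifold under a totally geodesic immersion.

\subsubsection*{Remarks}
\leavevmode
\begin{enumerate}
\item For real-analytic $g$, case (a) is the main theorem of Filip, Fisher and Lowe \cite[Thm.~1]{FFL}.
They also obtain case (b) when $g$ is real-analytic, $4\nmid n$ and $n\neq 134$ \cite[Thm.~4]{FFL}.
In the remaining dimensions they need further hypotheses, so there case (b) is new even for analytic metrics.

\item Cases (a) and (b) give the codimension one cases of the two conjectures in \cite[\S4.2]{FFL}, for $C^{2,\alpha}$ metrics.
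For the second conjecture one adds the theorem of Ratner \cite{Ratner} and Shah \cite{Shah}, by which a complete totally geodesic hypersurface of a closed hyperbolic $n$-manifold, $n\geq3$, is closed or dense.
The removal of analyticity is still listed as a conjecture in the introduction of \cite{Miller}.

\item Our contribution is the constancy of the curvature.
As in \cite{FFL}, arithmeticity is then supplied by Bader, Fisher, Miller and Stover \cite{BFMS}.
\end{enumerate}

Earlier results for smooth metrics place extra conditions on the hypersurfaces or on the ambient manifold.
Zeghib \cite{Zeghib} proved closedness and finiteness for hypersurfaces without self-intersections.
Lowe \cite{Lowe} proved rigidity theorems for hypersurfaces of curvature $-1$ in manifolds of curvature at most $-1$ that are homotopy equivalent to hyperbolic ones.
After \cite{FFL}, Marshall Reber and Terek \cite{MRT} extended the real-analytic theorem to magnetic systems, and Hanson \cite{Hanson} proved an analogue for totally geodesic submanifolds of $M\times M$ transverse to the factors.

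Read as a finiteness statement, Theorem~\ref{thm:main} can be made locally uniform in the metric.

\begin{theoremintro}\label{thm:uniform}
Let $g$ be a $C^{2,\alpha}$ metric of negative, nonconstant sectional curvature on a closed connected manifold of dimension $n\geq3$.
There are a number $N$ and a $C^2$-neighborhood of $g$ with the following property.
For each $C^2$ metric in this neighborhood, all complete totally geodesic immersed hypersurfaces are closed, and both their number and their total volume are at most $N$.
\end{theoremintro}

The proof of Theorem~\ref{thm:main} needs only that the hypersurfaces stay in a compact set, so it also applies in infinite volume.

\begin{theoremintro}\label{thm:noncompact}
Let $M$ be a complete connected Riemannian manifold of dimension $n\geq 3$, whose metric is locally $C^{2,\alpha}$ and whose sectional curvature lies between two negative constants.
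Unless $M$ is closed and of constant curvature, each compact subset of $M$ contains only finitely many complete totally geodesic immersed hypersurfaces, and these are closed.
\end{theoremintro}

\noindent In particular, if such an $M$ is noncompact and has compact convex core, then it has finitely many closed totally geodesic hypersurfaces.
For locally symmetric $M$ this consequence is contained in the work of Lee and Oh \cite{LeeOh}, who also allow cusps and higher codimension.

\subsubsection*{Proof Outline}
The argument of \cite{FFL} starts from the fact that the tangent planes to totally geodesic hypersurfaces form an analytic set, so that infinitely many hypersurfaces yield a continuous family.
For a smooth metric the set is only closed, and it could a priori be transversally a Cantor set.
We produce the continuous family in a different way.

We first linearize.
When hypersurfaces accumulate on $L$, their rescaled distance functions converge to a solution of an overdetermined equation $\nabla^2f=fQ$ on $L$.
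We show that on a minimal set of non-isolated hypersurfaces this equation has the largest possible space of solutions.
Otherwise each hypersurface in the set would have a distinguished point at infinity, shared by all its neighbors, and recurrence rules this out.
It follows that the ambient curvature tensor is that of hyperbolic space at all points of these hypersurfaces.
The equation $\nabla^2f=fQ$ was studied in general by He, Petersen and Wylie \cite{HPW}, and we borrow two computations from them.
In constant curvature, Miller \cite{Miller} uses a blow-up at a closed hypersurface for a different purpose.

The metric is now hyperbolic along a closed set, which might still be very small.
This is nevertheless enough to define a height for the hypersurfaces tangent to $L$ at a given point at infinity, and heights transform by affine maps of $\bR$.
That allows us to adapt the minimal set argument which Margulis \cite{Margulis} introduced for unipotent flows, and which was applied to geodesic planes in constant curvature in \cite{Shah,MMO}.
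The outcome is a half-space foliated by totally geodesic hypersurfaces.
The Codazzi equation then gives constant curvature, much as in Cartan's axiom of planes.

\section{Preliminaries from comparison geometry}

\paragraph{Outline of section}
In \S\ref{ssec:hyperplanes} we set up the space of totally geodesic hypersurfaces of the universal cover.
In \S\ref{ssec:distance} we collect estimates for their distance functions.

\subsection{Hyperplanes}\label{ssec:hyperplanes}

\subsubsection{Setup}\label{sssec:setup}
Let $M=X/\Gamma$ be complete, of dimension $n\geq3$, with universal cover $X$.
Assume that the metric is locally $C^{2,\alpha}$, with sectional curvature in $[-b^2,-a^2]$ where $0<a\le b$.
Fix a compact set $K\subset M$ and a compact set $\tK\subset X$ that projects onto $K$.
We use the convention $R(u,w)=[\nabla_u,\nabla_w]-\nabla_{[u,w]}$, and for a unit vector $\nu$ we put
\[
Q_\nu u:=-R(u,\nu)\nu .
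\]
This is a symmetric operator, with eigenvalues in $[a^2,b^2]$ on $\nu^\perp$.
We identify symmetric operators with bilinear forms.
Geodesics have unit speed, and $\partial$ denotes the boundary at infinity.

A \emph{hyperplane} is a complete connected totally geodesic hypersurface $L\subset X$ \emph{together with a unit normal field} $\nu_L$.
For each $x\in L$ we have $L=\exp_x(\nu_L(x)^\perp)$, and $L$ contains the geodesic between any two points of $L\cup\partial L$.
The field $\nu_L$ is parallel along $L$, which gives the Codazzi equation
\begin{equation}\label{eq:codazzi}
R(u,w)\nu_L=0\qquad\text{for }u,w\in T_xL.
\end{equation}
Let $\rho_L\colon X\to\bR$ be the signed distance to $L$, with $\nabla\rho_L=\nu_L$ on $L$.

\subsubsection{Regularity and convergence}\label{sssec:convergence}
This paragraph uses only that the metric is $C^2$.
The geodesic flow is then $C^1$, and the Jacobi equation and the usual comparison theorems hold.
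In coordinates, a hyperplane is locally the graph of a function $u$ that solves a system
\[
\partial_j\partial_ku=\Psi_{jk}(x,u,\partial u),
\]
where $\Psi$ is built from the Christoffel symbols and is $C^1$.
So hyperplanes are $C^3$.
The normal exponential map of $L$ is a $C^1$ diffeomorphism, so $\nabla\rho_L$ is $C^1$ and $\rho_L$ is $C^2$.
Isometries between $C^2$ metrics are $C^2$ by \cite{CH}, so on a hyperplane of constant curvature we may compute Hessians in the standard models.

Write $L_i\to L$ if $\nu_{L_i}(x_i)\to\nu_L(x)$ for some $x_i\in L_i$ and $x\in L$.
If normals $\nu_{L_i}(x_i)$ converge to any vector $\nu$, then $L_i$ converges to $\exp(\nu^\perp)$ locally in $C^1$.
The system above shows that the local graphs converge in $C^2$ and that the limit is totally geodesic.
Hence the hyperplanes that meet a given compact set form a compact metrizable space.
Also, $L_i\to L$ implies $\rho_{L_i}\to\rho_L$ locally in $C^1$.
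These convergence statements remain true, for the same reasons, when $L_i$ is a hyperplane for a metric $g_i$ and $g_i\to g$ in $C^2$.

\subsubsection{Recentering and minimal sets}\label{sssec:recentering}
Let $\cH$ be the closed $\Gamma$-invariant set of hyperplanes contained in $\Gamma\tK$.
Suppose we are given a sequence of configurations with basepoints $x_i\in\Gamma\tK$.
To \emph{recenter at $x_i$} is to translate the $i$-th configuration by an element of $\Gamma$ that takes $x_i$ into $\tK$, and then pass to a convergent subsequence.

Every $\Gamma$-orbit in $\cH$ meets the compact set of hyperplanes that intersect $\tK$.
By Zorn's lemma, every nonempty closed invariant subset of $\cH$ therefore contains a minimal one.

\begin{lemma}[Discrete invariant sets]\label{lem:discrete}
A closed, discrete, $\Gamma$-invariant subset of $\cH$ consists of finitely many orbits.
The stabilizer $\Gamma_L$ of each of its members $L$ acts cocompactly on $L$.
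\end{lemma}

\begin{proof}
Only finitely many members meet $\tK$, and these represent all orbits.
If $\gamma_1L,\dots,\gamma_mL$ are the translates of $L$ that meet $\tK$, then $L\subset\Gamma_L\bigcup_j\gamma_j^{-1}\tK$.
\end{proof}

\subsection{Distance functions}\label{ssec:distance}

\subsubsection{Hessians}\label{sssec:hessians}
Let $\rho=\rho_L$.
Along geodesics normal to $L$, the Hessian $S=\nabla^2\rho$ solves $S'+S^2=Q_{\nabla\rho}$, with $S=0$ on $L$.
Where $\rho\geq0$, comparison gives
\begin{equation}\label{eq:comparison}
a\tanh(a\rho)\,(g-d\rho^2)\le\nabla^2\rho\le b\tanh(b\rho)\,(g-d\rho^2),
\end{equation}
and the same holds for $-\rho$ on the other side.
In particular $\|\nabla^2\rho\|\le b^2|\rho|$.
The curvature tensor is uniformly $\alpha$-H\"older on bounded neighborhoods of $\Gamma\tK$.
Integrating the Riccati equation thus gives, uniformly in $L\in\cH$,
\begin{equation}\label{eq:expansion}
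\nabla^2\rho=\rho\,Q_{\nabla\rho}+O(|\rho|^{1+\alpha})\qquad\text{where }|\rho|\le1 .
\end{equation}
The lower bound in \eqref{eq:comparison} also holds when $\rho>0$ is the distance to a complete geodesic.
At a given point, $a$ can be replaced in this bound by any $\kappa>0$ such that the curvature is at most $-\kappa^2$ along the perpendicular from that point to the geodesic.

\subsubsection{Restriction to a geodesic}\label{sssec:geodesic}
Let $c$ be a geodesic and let $r=\rho_L\circ c$.
The function $|r|$ is convex.
By \eqref{eq:comparison}, $\phi=\sinh(a|r|)$ satisfies $\phi''\geq a^2\phi$ wherever $\phi>0$.
So $r$ is unbounded on $\bR$ unless it vanishes identically, and the maximum principle gives
\begin{equation}\label{eq:maxprinciple}
\phi(t)\le\phi(0)e^{-at}+\phi(T)e^{-a(T-t)}\qquad\text{for }0\le t\le T.
\end{equation}
If $c(+\infty)\notin\partial L$ then $|r(t)|\to\infty$.
If $c(+\infty)\in\partial L$ then $|r|$ is nonincreasing, and \eqref{eq:maxprinciple} together with convexity gives
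\begin{equation}\label{eq:decay}
|r(t)|+|r'(t)|\le Ce^{-at}\qquad\text{for }t\geq0,
\end{equation}
where $C$ depends only on $a$ and an upper bound for $|r(0)|$.
The same estimate holds for the distance to a geodesic that ends at $c(+\infty)$.

\subsubsection{Deviation of two hyperplanes}
For hyperplanes $L,P$ and a point $x\in L$, define
\[
\Delta_x(L,P):=|\rho_P(x)|+|\nabla\rho_P(x)-\nu_L(x)| .
\]
This is continuous in $(x,L,P)$ and vanishes exactly when $L=P$.
It equals $2$ if $P$ is $L$ with the opposite normal.
The bound in (ii) below does not depend on $d(x,y)$, which will be used repeatedly.

\begin{lemma}[Propagation of closeness]\label{lem:deviation}
There is $C_0=C_0(a,b)\geq1$ such that, for $x,y\in L$ and with $\Delta_x=\Delta_x(L,P)$:
\begin{enumerate}
\item $\Delta_y\le e^{C_0d(x,y)}\Delta_x$;
\item if $\Delta_x\le\delta\le1$ and $|\rho_P(y)|\le\delta$, then $\Delta_y\le C_0\delta$;
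\item if $0<\Delta_x<2$, then $\rho_P$ is unbounded on $L$.
\end{enumerate}
\end{lemma}

\begin{proof}
Along the segment from $x$ to $y$, put $r=\rho_P$ and $E=\nabla\rho_P-\nu_L$.
Since $\nu_L$ is parallel and normal to the segment, $|r'|\le|E|$ and $|E'|\le b^2|r|$.
Gronwall's inequality gives (i).
In (ii), \eqref{eq:maxprinciple} yields $\int|r|\le2a^{-2}\sinh(a)\,\delta$, which bounds the change in $|E|$.
In (iii) the underlying sets of $L$ and $P$ differ, so $\rho_P$ is not identically zero on some geodesic of $L$.
\end{proof}

\begin{lemma}[Exact rate of decay]\label{lem:ode}
Let $r$ be a positive bounded $C^2$ function on $[0,\infty)$ with $r''=qr$ and $q\geq0$.
Let $B,\theta>0$.
\begin{enumerate}
\item If $q\geq1-Be^{-\theta t}$, then $r(t)\le e^{B/\theta}r(0)e^{-t}$.
\item If $|q-1|\le Be^{-\theta t}$, then $e^tr(t)$ has a limit $\ell>0$, and
\[
\big|\log\big(e^tr(t)/\ell\big)\big|\le(B/\theta)\,e^{-\theta t}\qquad\text{for }t\geq0.
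\]
\end{enumerate}
\end{lemma}

\begin{proof}
As $r$ is convex and bounded, $w=-r'/r$ is nonnegative.
The function $u=w-1$ satisfies
\[
u'=w^2-q=(w+1)u+(1-q),\qquad\big(\log(e^tr)\big)'=-u .
\]
Suppose $u(t_0)<-Be^{-\theta t_0}$.
Then $u'\le u(t_0)+Be^{-\theta t_0}<0$ at every $t\geq t_0$ where $u(t)\le u(t_0)$.
Hence $u\to-\infty$, which contradicts $u\geq-1$.
So $u\geq-Be^{-\theta t}$, and (i) follows by integration.

Under the hypothesis of (ii), $u(t_0)>Be^{-\theta t_0}$ would in the same way force $u\to+\infty$.
Then $w'\geq w^2-1-B$ would make $w$ blow up in finite time.
So $|u|\le Be^{-\theta t}$, and (ii) follows.
\end{proof}

\section{Proof of the Main Theorem}

\subsection{Proof outline}

We keep the notation of \S\ref{ssec:hyperplanes}.
The theorems of the introduction are deduced in \S\ref{ssec:deduction} from the next statement.

\begin{theorem}[Accumulation forces constant curvature]\label{thm:core}
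If $\cH$ is not discrete, then $K=M$ and $M$ has constant curvature.
\end{theorem}

\subsubsection{Main steps in the proof}
Assume that $\cH$ is not discrete.
Its non-isolated points form a nonempty closed invariant set.
We fix a minimal nonempty closed invariant subset $\cY$ of this set.
The set $\cY$ itself may be discrete, for instance when it consists of lifts of one closed hypersurface.
\begin{description}
\item[Step 1] After rescaling, all sectional curvatures of $X$ equal $-1$ at the points of every $L\in\cY$ (\S\ref{ssec:linear}).
\item[Step 2] The hyperplanes tangent to $L\in\cY$ at a point $\xi\in\partial L$ are level sets of a single function on $X$ (\S\ref{ssec:tangent}).
\item[Step 3] For suitable $L$ and $\xi$, all level sets on one side of $L$ are hyperplanes, and this forces constant curvature (\S\ref{ssec:drift}).
\end{description}

\subsection{The linearized equation}\label{ssec:linear}

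\subsubsection{Setup}\label{sssec:linear_setup}
For $L\in\cH$ define
\[
V_L:=\{f\in C^2(L)\ :\ \nabla_u\nabla f=f\,Q_{\nu_L}u\ \text{ for all }u\in TL\}.
\]
Along any geodesic of $L$, the pair $(f,\nabla f)$ solves a linear ODE with bounded coefficients.
So $f\in V_L$ is determined by its $1$-jet at one point, and $\dim V_L\le n$.

The restriction of $f$ to a geodesic satisfies $f''=qf$ with $a^2\le q\le b^2$, so $ff'$ is nondecreasing.
Therefore $f$ is bounded on a ray if and only if $ff'\le0$ along the whole ray.
In that case $|f(t)|\le|f(0)|e^{-at}$, by the maximum principle.

When $L_i\to L$, convergence of functions on $L_i$ to a function on $L$ is understood in the graph coordinates of \S\ref{sssec:convergence}.

\begin{lemma}[Limits are solutions]\label{lem:limits}
Let $L_i\to L$ in $\cH$, and let $x_i\in L_i$ converge.
Suppose that functions $f_i$ on $L_i$ are given in one of two ways:
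\begin{enumerate}
\item $f_i\in V_{L_i}$, with bounded $1$-jets at $x_i$;
\item $f_i=\rho_{P_i}/\delta_i$, where $P_i\in\cH$, $0<\delta_i\to0$ and $\Delta_{x_i}(L_i,P_i)=O(\delta_i)$.
\end{enumerate}
Then a subsequence of $f_i$ converges locally in $C^1$ to an element of $V_L$.
\end{lemma}

\begin{proof}
In case (ii), Lemma~\ref{lem:deviation}(i) shows that $\rho_{P_i}$ and $\nabla\rho_{P_i}-\nu_{L_i}$ are $O(\delta_i)$ on balls of any fixed radius about $x_i$ in $L_i$.
Since $L_i$ is totally geodesic, the Hessian of a restriction to $L_i$ is the restriction of the Hessian.
So \eqref{eq:expansion} gives $\nabla^2f_i=f_iQ_{\nu_{L_i}}+o(1)$ on these balls.
In case (i) this holds with no error term.
In both cases the $f_i$ are locally bounded in $C^2$, so a subsequence converges in $C^1$.
The equation shows that the second derivatives converge too, and that the limit lies in $V_L$.
\end{proof}

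\subsubsection{Solutions over the minimal set}\label{sssec:continuity}
Let $L\in\cY$ and $x\in L$, and choose $P_i\to L$ in $\cH$ with $P_i\neq L$.
Apply Lemma~\ref{lem:limits}(ii) with $\delta_i=\Delta_x(L,P_i)$.
As $\nabla\rho_{P_i}(x)$ and $\nu_L(x)$ are unit vectors, the normal component of their difference is $O(\delta_i^2)$.
So the limit $f$ satisfies $|f(x)|+|\nabla f(x)|=1$, and $V_L\neq0$.

Next apply Lemma~\ref{lem:limits}(i) to bases with orthonormal $1$-jets.
It shows that $\dim V_L$ is upper semicontinuous.
By minimality, $\dim V_L$ is a constant $k\geq1$ on $\cY$.
The limit of such bases is then again a basis, which gives:
\begin{itemize}
\item[$(*)$] If $L_i\to L$ in $\cY$, then along a subsequence every $f\in V_L$ is a local $C^1$ limit of elements of $V_{L_i}$.
\end{itemize}

\subsubsection{Sinks}\label{sssec:sinks}
Call a ray $c$ in $L\in\cY$ \emph{decaying} if every $f\in V_L$ is bounded on $c$.
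By $(*)$ and the criterion $ff'\le0$, a limit of decaying rays in members of $\cY$ is decaying.

Whether a ray in $L$ is decaying depends only on its endpoint.
Indeed, if $f\in V_L$ is bounded on $c$, then it decays exponentially along $c$, and so does its Hessian.
Hence $(f,\nabla f)$ is bounded on $c$, and by the ODE it is bounded on every bounded neighborhood of $c$ in $L$.

We call the endpoint of a decaying ray a \emph{sink} of $L$.
Since the ray may start at any point of $L$, the members of $\cY$ that have a sink form a closed invariant set.

\begin{proposition}[The solution space is maximal]\label{prop:maximal}
For every $L\in\cY$ we have $\dim V_L=n$.
\end{proposition}

\begin{proof}
Suppose that $k\le n-1$.
We establish three claims and then reach a contradiction.

\smallskip
\noindent\textbf{Claim 1.} \emph{Every member of $\cY$ has a sink.}

Choose $L\in\cY$, $f_0\in V_L$ and $x\in L$ with $f_0(x)\neq0$.
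The elements of $V_L$ that vanish at $x$ form a space of dimension $k-1<\dim L$.
So some unit vector $v\in T_xL$ is orthogonal to all their gradients, and they all vanish on the geodesic $c(t)=\exp_x(tv)$.
Thus every $f\in V_L$ is a multiple of $f_0$ along $c$.
Replacing $v$ by $-v$ if necessary, we have $f_0f_0'\le0$ at $t=0$.
Then $ff'\le0$ on $(-\infty,0]$ for all $f\in V_L$.

Recenter at $c(-i)$.
By $(*)$, the segments $c([-i,0])$ converge to a decaying ray in a member of $\cY$.
The claim follows from \S\ref{sssec:sinks} and minimality.

\smallskip
\noindent\textbf{Claim 2.} \emph{There is $\varepsilon\in(0,1]$ with the following property.
If $L\in\cY$, $P\in\cH$ and $\Delta_x(L,P)<\varepsilon$ for some $x\in L$, then $\partial P$ contains every sink of $L$.}

If not, there are $L_i,P_i,x_i$ with $\delta_i:=\Delta_{x_i}(L_i,P_i)\to0$, and sinks $\xi_i$ of $L_i$ with $\xi_i\notin\partial P_i$.
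In particular $\delta_i>0$.
Let $c_i$ be the ray from $x_i$ to $\xi_i$, and let $r_i=\rho_{P_i}\circ c_i$.
We have $|r_i(0)|\le\delta_i$ and $|r_i(t)|\to\infty$, so there is a last time $t_i$ with $|r_i(t_i)|=\delta_i$.
At this time $r_ir_i'\geq0$, and Lemma~\ref{lem:deviation}(ii) gives $\Delta_{c_i(t_i)}(L_i,P_i)\le C_0\delta_i$.

Recenter at $c_i(t_i)$ and apply Lemma~\ref{lem:limits}(ii).
We obtain $L\in\cY$, a decaying ray in $L$, and $f\in V_L$ whose restriction to the ray has $|f(0)|=1$ and $f(0)f'(0)\geq0$.
This contradicts $|f(t)|\le e^{-at}$.

\smallskip
\noindent\textbf{Claim 3.} \emph{There are disjoint $L_0\in\cY$ and $P_0\in\cH$ with $\Delta_y(L_0,P_0)<\varepsilon$ for some $y\in L_0$.}

Put $\eta=\varepsilon/(2C_0)$.
Take $L\in\cY$, $x\in L$ and $P_i\to L$ in $\cH$ with $0<\delta_i:=\Delta_x(L,P_i)\le\eta$.
By Lemma~\ref{lem:deviation}(iii) there is $y_i\in L$ with $|\rho_{P_i}(y_i)|=\eta$.
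Part (ii) of that lemma gives
\[
\eta\le\Delta_{y_i}(L,P_i)\le\varepsilon/2,\qquad \Delta_z(L,P_i)\le C_0\delta_i\quad\text{for all }z\in L\cap P_i .
\]
By part (i), $\rho_{P_i}$ has no zero on a ball in $L$ about $y_i$ whose radius tends to infinity.

Recentering at $y_i$ yields $L_0\in\cY$, $P_0\in\cH$ and $y\in L_0$, with $|\rho_{P_0}(y)|=\eta$ and $\Delta_y(L_0,P_0)\le\varepsilon/2$.
Moreover $\rho_{P_0}$ does not change sign on $L_0$.
At a common point, $L_0$ and $P_0$ would therefore have the same tangent space, and so they would coincide as sets.
This is impossible because $y\notin P_0$.

\smallskip
\noindent\textbf{Conclusion.}
Since $L_0$ and $P_0$ are disjoint, $\partial L_0\cap\partial P_0$ has at most one point.
By Claims 1 and 2 it equals $\{\xi\}$, where $\xi$ is a sink of $L_0$.
Let $\cU$ be the set of $L\in\cY$ that contain a point $z$ with $\Delta_z(L,L_0)<\varepsilon$ and $\Delta_z(L,P_0)<\varepsilon$.
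This is an open neighborhood of $L_0$ in $\cY$.
By Claim 2, every sink of every $L\in\cU$ equals $\xi$.
Hence $\gamma L_0\in\cU$ implies that $\gamma$ lies in the stabilizer $\Gamma_\xi$.

By minimality $\Gamma\cU=\cY$.
By compactness there is a finite set $\Phi\subset\Gamma$ such that each member of $\cY$ meeting $\tK$ is moved into $\cU$ by some element of $\Phi$.
Given $x\in L_0$, choose $\gamma\in\Gamma$ with $\gamma x\in\tK$, and then $\sigma\in\Phi$ with $\sigma\gamma L_0\in\cU$.
Then $\sigma\gamma\in\Gamma_\xi$ and $\sigma\gamma x\in\Phi\tK$.
This proves
\[
L_0\subset\Gamma_\xi\cdot\Phi\tK .
\]
A discrete group of isometries of $X$ that fixes $\xi$ either preserves each horosphere centered at $\xi$, or preserves a geodesic \cite[\S3.1]{Bowditch}.
In the first case a Busemann function at $\xi$ would be bounded on $L_0$, although $\xi\in\partial L_0$.
In the second case $\partial L_0$ would have at most two points, although it is a sphere of dimension $n-2\geq1$.
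\end{proof}

The vector field $W$ and the argument for the constancy of $\lambda$ in the next proof come from \cite[\S1, \S3]{HPW}.
We arrange the computation so that the curvature is never differentiated.

\begin{proposition}[Constant curvature along the minimal set]\label{prop:curvature}
There is $\lambda>0$ such that, for all $L\in\cY$ and $x\in L$, every $2$-plane in $T_xX$ has sectional curvature $-\lambda$.
\end{proposition}

\begin{proof}
Fix $L\in\cY$ and write $Q=Q_{\nu_L}$.
By Proposition~\ref{prop:maximal}, elements of $V_L$ realize every $1$-jet at every point.
For $f_1,f_2\in V_L$ let $W=f_1\nabla f_2-f_2\nabla f_1$.
Then $\nabla_wW=df_1(w)\nabla f_2-df_2(w)\nabla f_1$.
So $W$ is $C^2$, and
\[
\nabla^2_{u,w}W=\ip{Qu,w}W-\ip{W,w}Qu .
\]
Skew-symmetrize in $u,w$.
Since $W(x)$ is an arbitrary vector $z\in T_xL$, we get
\begin{equation}\label{eq:tangential}
R(u,w)z=\ip{z,u}Qw-\ip{z,w}Qu\qquad\text{for }u,w,z\in T_xL .
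\end{equation}
For orthonormal $u,w$ this gives $\ip{Qw,u}=\ip{R(u,w)u,u}=0$.
Hence $Q=\lambda\,\mathrm{id}$ on $TL$, for a positive continuous function $\lambda$.
By \eqref{eq:codazzi} and \eqref{eq:tangential}, all components of $R$ at $x$ are those of constant curvature $-\lambda(x)$.

For $f\in V_L$ we now have $d|\nabla f|^2=\lambda\,d(f^2)$.
Near a point where $f\,df\neq0$, it follows that $|\nabla f|^2$ is a function of $f^2$, and hence so is its derivative $\lambda$.
As $\dim L\geq2$, we can apply this to two solutions that are nonzero at $x$ and have independent differentials there.
So $\lambda$ is constant near $x$, and thus on $L$.
Its value is a continuous invariant function of $L\in\cY$, which is constant by minimality.
\end{proof}

\subsection{Hyperplanes tangent at infinity}\label{ssec:tangent}

\subsubsection{Setup}
Rescale the metric so that $\lambda=1$, and let $a,b,C_0$ refer to the new metric.
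Each $L\in\cY$ is now isometric to $\bH^{n-1}$.

Let $\Bus\cong\partial X\times\bR$ be the space of all Busemann functions on $X$, with no normalization and with the topology of locally uniform convergence.
Consider the closed subset
\[
\cB:=\{(L,\beta)\in\cY\times\Bus\ :\ \text{the center of $\beta$ lies in }\partial L\}.
\]
Given $\omega=(L,\beta)\in\cB$, we write $\xi$ for the center of $\beta$, and $c_x$ for the ray from $x\in X$ to $\xi$.
Our sign convention is $\beta(c_x(t))=\beta(x)-t$.
The set $O_\omega:=L\cap\{\beta=0\}$ is a horosphere of $L$, so in its induced metric it is Euclidean space $\bR^{n-2}$.
Finally, let $\cH_\xi:=\{P\in\cH:\xi\in\partial P\}$.

\begin{lemma}[Renormalized distance]\label{lem:ell}
Let $\omega=(L,\beta)\in\cB$ and $P\in\cH_\xi$.
\begin{enumerate}
\item For every $x\in X$ the limit
\[
\ell_P(x):=\lim_{t\to\infty}e^{t-\beta(x)}\rho_P(c_x(t))
\]
exists, and it depends continuously on $(\omega,P,x)$.
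It equals $e^{-\beta(x)}\rho_P(x)$ times a factor in $[1/C,C]$, where $C$ is uniform when $d(x,L)+d(x,P)$ is bounded.
In particular $\ell_P$ and $\rho_P$ have the same sign and the same zeros.
\item If $\beta(x)=\beta(y)$, then $d(c_x(t),c_y(t))=O(e^{-t})$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Put $r=\rho_P\circ c_x$.
If $x\in P$ then $r\equiv0$.
Otherwise $r$ never vanishes, and $q:=r''/r$ lies in $[0,b^2]$ by \eqref{eq:comparison}.
By \eqref{eq:decay}, the quantities $r(t)$, $r'(t)$ and $d(c_x(t),L)$ are $O(e^{-at})$.
By Proposition~\ref{prop:curvature} and H\"older continuity, the curvature tensor at $c_x(t)$ differs from that of constant curvature $-1$ by $O(e^{-a\alpha t})$.
So \eqref{eq:expansion} gives
\[
q=\ip{Q_{\nabla\rho_P}c_x',c_x'}+O(|r|^\alpha)=1-(r')^2+O(e^{-a\alpha t})=1+O(e^{-a\alpha t}).
\]
The constants are uniform when $d(x,L)+d(x,P)$ is bounded.
Now apply Lemma~\ref{lem:ode}(ii) to $|r|$.
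It gives the two-sided bound, and it shows that the convergence is locally uniform in $(\omega,P,x)$, which implies continuity.

(ii) By the triangle inequality we may assume that $y\in L$ and $x\neq y$.
Let $r(t)>0$ be the distance from $c_x(t)$ to the complete geodesic that extends $c_y$.
This geodesic lies in $L$, so along the perpendicular from $c_x(t)$ the curvature is at most $-\kappa^2$, with $\kappa=1-O(r^\alpha)$ and $\kappa\geq a$.
By \S\ref{sssec:hessians} and \eqref{eq:decay},
\[
r''\geq\kappa\tanh(\kappa r)\big(1-(r')^2\big)\geq\big(1-O(e^{-a\alpha t})\big)\,r .
\]
Lemma~\ref{lem:ode}(i) gives $r(t)=O(e^{-t})$.
If $c_y(s)$ is the foot of the perpendicular, then $|s-t|\le r(t)$ because $\beta$ is $1$-Lipschitz.
Hence $d(c_x(t),c_y(t))\le2r(t)$.
\end{proof}

The function $\ell_P$ depends on $\beta$.
For $\omega=(L,\beta)$ we write $\ell_\omega:=\ell_L$.
In the upper half-space model of $\bH^n$ with $\xi=\infty$, it would be a horizontal linear coordinate that vanishes on $L$.

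\subsubsection{Tangency}\label{sssec:tangency}
Let $P,P'\in\cH_\xi$.
The Hessians of $\rho_P$ and $\rho_{P'}$ at $c_x(t)$ are $O(e^{-at})$.
So $|\nabla\rho_P-\nabla\rho_{P'}|(c_x(t))$ converges as $t\to\infty$, locally uniformly in all the data.
By Lemma~\ref{lem:ell}(ii), the limit does not depend on $x$.
We say that $P$ and $P'$ are \emph{tangent at $\xi$} if the limit is zero.
This is an equivalence relation on $\cH_\xi$, and a closed condition on $(\omega,P,P')$.

\begin{proposition}[Heights]\label{prop:heights}
Let $\omega=(L,\beta)\in\cB$.
\begin{enumerate}
\item If $P\in\cH_\xi$ is tangent to $L$ at $\xi$, then $\ell_\omega-\ell_P$ is a constant $h$, which we call the \emph{height} of $P$ over $\omega$.
We have $P=\{\ell_\omega=h\}$, with positive side $\{\ell_\omega>h\}$.
Thus $P$ is determined by $\omega$ and $h$, and we denote it by $P(\omega,h)$.
\item Suppose that $\omega_i\to\omega$ in $\cB$, that $h_i\to h$, and that each $P(\omega_i,h_i)$ exists.
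Then $P(\omega,h)$ exists and is the limit of $P(\omega_i,h_i)$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) Both $\ell_\omega$ and $\ell_P$ are constant along geodesics that end at $\xi$.
So it suffices to compare points $x,y$ with $\beta(x)=\beta(y)$.
Let $\psi=\rho_L-\rho_P$.
The segment from $c_x(t)$ to $c_y(t)$ has length $O(e^{-t})$.
On it $\nabla\psi$ tends to zero uniformly, by tangency and the bound on Hessians.
Hence $\psi(c_x(t))-\psi(c_y(t))=o(e^{-t})$, and $\ell_\omega-\ell_P$ is constant.
The remaining assertions follow from Lemma~\ref{lem:ell}(i).

(ii) Apply Lemma~\ref{lem:ell}(i) at points with $\rho_L=\pm1$ and $\beta\to-\infty$.
It shows that $\ell_\omega$ is unbounded above and below.
Choose $x_\pm$ with $\ell_\omega(x_-)<h<\ell_\omega(x_+)$.
For large $i$, the hyperplane $P(\omega_i,h_i)$ meets the segment $[x_-,x_+]$, so the sequence is relatively compact.
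Each of its limit points is tangent to $L$ at $\xi$ and has height $h$.
\end{proof}

The next lemma takes the place of the polynomial divergence of unipotent orbits.
When $n=3$, a half-space of $O_\omega$ is a half-line.

\begin{lemma}[Closeness on half a horosphere]\label{lem:halfspace}
Let $\omega=(L,\beta)\in\cB$ and $P\in\cH$.
Suppose that $\Delta_y(L,P)\le1/C_0$ for all $y$ in a Euclidean half-space $O^+\subset O_\omega$.
Then $P$ belongs to $\cH_\xi$ and is tangent to $L$ at $\xi$.
\end{lemma}

\begin{proof}
A sequence that leaves every compact subset of $O_\omega$ converges to $\xi$.
Since $O^+$ stays at bounded distance from $P$, we get $\xi\in\partial P$.

Use coordinates $(y,t)\in O_\omega\times\bR$ on $L$ in which the metric is $e^{-2t}dy^2+dt^2$ and $\beta=-t$.
The functions $F_t(y):=e^t\rho_P(y,t)$ converge to $\ell_P(y)$.
We have $|\partial_j|=e^{-t}$ and $\nabla_{\partial_j}\partial_m=e^{-2t}\delta_{jm}\partial_t$.
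So, locally uniformly in $y$,
\[
\partial_j\partial_mF_t=e^t\,\nabla^2\rho_P(\partial_j,\partial_m)+e^{-t}\delta_{jm}\,\partial_t\rho_P=O(e^{-t}).
\]
Thus $\ell_P$ is affine on $O_\omega$, and $\partial_jF_t\to\partial_j\ell_P$.
By Lemma~\ref{lem:ell}(i), $\ell_P$ is bounded on $O^+$, so it is constant on $O_\omega$.
Therefore $d\rho_P(e^t\partial_j)=\partial_jF_t\to0$.
Also $d\rho_P(\partial_t)\to0$, by \eqref{eq:decay}.

The vectors $e^t\partial_j$ and $\partial_t$ form an orthonormal frame of $L$.
Hence $|\nabla\rho_P-\nu_L|$ tends to $0$ or to $2$ along $c_y$.
Take $y\in O^+$.
Since $|\rho_P|$ is nonincreasing along $c_y$, Lemma~\ref{lem:deviation}(ii) gives $\Delta(L,P)\le1$ along $c_y$.
So the limit is $0$.
\end{proof}

\subsection{Drift along horospheres}\label{ssec:drift}

\subsubsection{Setup}
Every $\Gamma$-orbit in $\cB$ meets the compact set of those $\omega$ with $O_\omega\cap\tK\neq\emptyset$.
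So we can fix a minimal nonempty closed invariant subset $\cB_0\subset\cB$.
It plays the role of the minimal set for the unipotent subgroup in \cite{Margulis}.
For $\omega=(L,\beta)\in\cB$ and $(s,h)\in\bR^2$ such that $P(\omega,h)$ exists, put
\[
\omega\cdot(s,h):=\big(P(\omega,h),\,\beta-s\big)\in\cH\times\Bus .
\]
This operation commutes with $\Gamma$.
By Proposition~\ref{prop:heights}(ii), it is continuous and its domain is closed.

\begin{lemma}[Drift]\label{lem:drift}
Let $\cC\subset\cB_0\times(\cH\times\Bus)$ be closed and invariant under the diagonal action of $\Gamma$.
Suppose that $\cC$ contains pairs $(\omega,\omega_i)$ with $\omega_i\to\omega$ and $\omega_i\neq\omega$.
Then $\cC$ contains pairs of the form $(\omega',\omega'\cdot(s,h))$ with $(s,h)$ nonzero and arbitrarily small.
\end{lemma}

\begin{proof}
For $\omega'=(L,\beta)\in\cB_0$, $\omega''=(P,\beta')\in\cH\times\Bus$ and $y\in O_{\omega'}$, set
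\[
D_y(\omega',\omega''):=\Delta_y(L,P)+|\beta'(y)| .
\]
Fix $0<\varepsilon\le1/C_0$.
We first find $(\omega',\omega'')\in\cC$ with $\omega'\neq\omega''$ and with $D_y\le\varepsilon$ on a half-space of $O_{\omega'}$.

If $D_y(\omega,\omega_i)<\varepsilon$ on all of $O_\omega$ for some $i$, we take that pair.
Otherwise fix $x\in O_\omega$, and let $y_i\in O_\omega$ be a point closest to $x$, in the Euclidean metric, at which $D(\omega,\omega_i)\geq\varepsilon$.
Since $\omega_i\to\omega$, the distance $R_i=|y_i-x|$ tends to infinity.
For large $i$ we have $D\le\varepsilon$ on the Euclidean ball of radius $R_i$ about $x$, with equality at its boundary point $y_i$.

Recenter at $y_i$.
The translates of $\omega_i$ stay in a compact set because $D_{y_i}=\varepsilon$, so we obtain a limit $(\omega',\omega'')\in\cC$.
We may assume that the inward normals of the balls at $y_i$ converge as well, and then the balls converge to a half-space of $O_{\omega'}$.
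On this half-space $D\le\varepsilon$, with equality at one point.
In particular $\omega'\neq\omega''$.

Write the pair we have found as $\omega'=(L,\beta)$ and $\omega''=(P,\beta')$, and let $y$ be a point of the half-space.
By Lemma~\ref{lem:halfspace}, $P=P(\omega',h)$ for some $h$.
By Lemma~\ref{lem:ell}(i), $|h|=|\ell_P(y)|\le C\varepsilon$ with $C$ independent of $\varepsilon$.
The function $\beta'$ is bounded on a sequence that converges to the center $\xi$ of $\beta$.
A horoball of $X$ accumulates in $\partial X$ only at its center, so $\beta'$ is also centered at $\xi$.
Thus $\beta'=\beta-s$ with $|s|=|\beta'(y)|\le\varepsilon$.
Finally $(s,h)\neq(0,0)$, because $\omega'\neq\omega''$.
\end{proof}

\begin{proposition}[A half-line of heights]\label{prop:halfline}
Let $\cZ\subset\cH$ be a closed invariant set that contains $\cY$, and suppose that no member of $\cY$ is isolated in $\cZ$.
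Then there is $J\in\{[0,\infty),(-\infty,0]\}$ such that $P(\omega,h)$ exists and belongs to $\cZ$ for all $\omega\in\cB_0$ and $h\in J$.
\end{proposition}

\begin{proof}
For $\omega\in\cB_0$ define
\begin{align*}
\Sigma&:=\{h\in\bR\ :\ P(\omega,h)\text{ exists and lies in }\cZ\},\\
G&:=\{(s,h)\in\bR^2\ :\ \omega\cdot(s,h)\text{ exists and lies in }\cB_0\}.
\end{align*}
For fixed $s$ and $h$, each of the two conditions defines a closed invariant set of $\omega\in\cB_0$.
By minimality, $\Sigma$ and $G$ do not depend on $\omega$.
Both sets are closed, and $0\in\Sigma$.

Identify $(s,h)$ with the affine map $\tau\mapsto h+e^{-s}\tau$ of $\bR$.
Let $(s,h)\in G$ and $\omega'=\omega\cdot(s,h)$.
Then $\ell_{\omega'}=e^s(\ell_\omega-h)$.
Since tangency at $\xi$ is an equivalence relation,
\[
P(\omega',\tau)=P(\omega,h+e^{-s}\tau),
\]
and either side exists if the other does.
It follows that the affine map $(s,h)$ preserves $\Sigma$.
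It also follows that
\[
\omega'\cdot(s',h')=\omega\cdot(s+s',h+e^{-s}h'),\qquad\omega'\cdot(-s,-e^sh)=\omega .
\]
So $G$ is a closed subgroup of the affine group of $\bR$, and it preserves $\Sigma$.

Next we show that $\Sigma\neq\{0\}$.
Let $\cC$ be the set of pairs $((L,\beta),(P,\beta))$ with $(L,\beta)\in\cB_0$ and $P\in\cZ$.
Lemma~\ref{lem:drift} applies because $L$ is not isolated in $\cZ$.
The pair it produces has $s=0$, so $h$ is a nonzero element of $\Sigma$.

Now we show that $G$ is not discrete.
By Lemma~\ref{lem:drift} with $\cC=\cB_0\times\cB_0$, it suffices to see that $\cB_0$ is not discrete.
If it were, only finitely many $\omega\in\cB_0$ would have $O_\omega\cap\tK\neq\emptyset$.
But $O_\omega$ is an unbounded subset of $\Gamma\tK$, so $\gamma O_\omega$ meets $\tK$ for infinitely many $\gamma\in\Gamma$.
Hence some $\gamma\neq1$ fixes $\omega$.
For $y\in O_\omega$, Lemma~\ref{lem:ell}(ii) then gives $d(c_y(t),\gamma c_y(t))\to0$.
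This is impossible, as $c_y$ stays in $\Gamma\tK$ and the injectivity radius of $M$ is bounded below on $K$.

Being closed and not discrete, $G$ contains a nontrivial one-parameter subgroup.
This subgroup consists either of all translations, or of all positive dilations about some point $\tau_0$.
For translations, or if $\tau_0\neq0$, the orbit of $0$ contains $[0,\infty)$ or $(-\infty,0]$.
If $\tau_0=0$, we use the orbit of a nonzero element of $\Sigma$, together with $0$.
\end{proof}

\subsubsection{Last step}
We now prove Theorem~\ref{thm:core}.
By minimality, either $\cY$ has no isolated point or it is discrete.
Apply Proposition~\ref{prop:halfline}, with $\cZ=\cY$ in the first case and $\cZ=\cH$ in the second.
Fix $\omega=(L,\beta)\in\cB_0$, and consider the open half-space
\[
X^+:=\{x\in X:\rho_L(x)\in J\setminus\{0\}\}.
\]
If $x\in X^+$ then $h=\ell_\omega(x)$ lies in $J$, and $x\in P(\omega,h)$.
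So $X^+$ is covered by members of $\cZ$ that are tangent to $L$ at $\xi$.
In particular $X^+\subset\Gamma\tK$.
The half-space $X^+$ contains arbitrarily large balls, and their centers can be translated into $\tK$.
Therefore
\begin{equation}\label{eq:cover}
\Gamma X^+=X,
\end{equation}
and so $K=M$.

\smallskip
\noindent\textbf{Case 1: $\cY$ has no isolated point.}
By \eqref{eq:cover}, every point of $X$ lies on a member of $\cY$.
Proposition~\ref{prop:curvature} shows that the curvature is constant.

\smallskip
\noindent\textbf{Case 2: $\cY$ is discrete.}
By Lemma~\ref{lem:discrete}, $\Gamma_L$ acts cocompactly on $L\cong\bH^{n-1}$, so $\Gamma_L\xi$ is dense in $\partial L$.
The group $\Gamma_L$ preserves $\nu_L$, and hence $X^+$.
Fix $x\in X^+$.
For each $\zeta\in\Gamma_L\xi$ there is then a hyperplane $P_\zeta\in\cH$ through $x$ that is tangent to $L$ at $\zeta$.
By compactness and \S\ref{sssec:tangency}, the same holds for every $\zeta\in\partial L$.
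By Proposition~\ref{prop:heights}(i), $P_\zeta$ is unique and disjoint from $L$.
Uniqueness implies that
\[
N(\zeta):=\nu_{P_\zeta}(x)\in T_xX
\]
depends continuously on $\zeta$.
If $\zeta\neq\zeta'$, then $N(\zeta)$ and $N(\zeta')$ are linearly independent, since otherwise $P_\zeta$ would contain the geodesic of $L$ from $\zeta$ to $\zeta'$.

We claim that the vectors $N(\zeta)$ span $T_xX$.
Let $U\subset T_xX$ be the cone of nonzero vectors whose geodesic rays meet $L$.
It is open, because these rays cross $L$ transversally.
Since $P_\zeta\cap L=\emptyset$, no vector in $U$ is orthogonal to any $N(\zeta)$.
On the other hand, a nonzero vector in $\overline U\setminus U$ points to some $\zeta\in\partial L$, and so it is orthogonal to that $N(\zeta)$.

Suppose that $w\neq0$ is orthogonal to every $N(\zeta)$, and take $v\in U$.
No vector on the line $v+\bR w$ is orthogonal to any $N(\zeta)$.
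So this line misses $\overline U\setminus U$, and it is contained in $U$.
It follows that both $w$ and $-w$ lie in $\overline U\setminus U$.
The geodesic through $x$ tangent to $w$ then has both endpoints in $\partial L$, so $x\in L$.
This contradiction proves the claim.

Let $\cR$ be the curvature operator on $\Lambda^2T_xX$.
By \eqref{eq:codazzi} it preserves $\Lambda^2(N(\zeta)^\perp)$.
Being symmetric, it also preserves the orthogonal complement $N(\zeta)\wedge T_xX$.
For $\zeta\neq\zeta'$, the two subspaces of the latter kind intersect in the line spanned by $N(\zeta)\wedge N(\zeta')$.
So this bivector is an eigenvector of $\cR$.
Its eigenvalue depends continuously on $(\zeta,\zeta')$ and takes finitely many values.
The space of pairs of distinct points in $\partial L\cong\mathbb{S}^{n-2}$ is connected, so the eigenvalue is constant.
By the claim these bivectors span $\Lambda^2T_xX$, and therefore $\cR$ is scalar.

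By \eqref{eq:cover}, the curvature operator is scalar at every point of $X$.
Schur's lemma now shows that the curvature is constant.
That lemma is valid for $C^2$ metrics, because the contracted Bianchi identity in the weak form
\[
\int\big\langle\mathrm{Ric}-\tfrac12\mathrm{scal}\cdot g,\ \nabla Y\big\rangle\,d\mathrm{vol}=0\qquad\text{for all }Y\in C_c^\infty(TX)
\]
passes to $C^2$ limits of smooth metrics.
This proves Theorem~\ref{thm:core}.\qed

\subsection{Proof of Theorems \ref{thm:main}, \ref{thm:uniform} and \ref{thm:noncompact}}\label{ssec:deduction}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:noncompact}]
The complete totally geodesic immersed hypersurfaces contained in $K$ are the projections of the members of $\cH$.
Unless $M$ is closed and of constant curvature, $\cH$ is discrete by Theorem~\ref{thm:core}.
Lemma~\ref{lem:discrete} then gives Theorem~\ref{thm:noncompact}.
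Taking $K=M$ gives constant curvature in both cases of Theorem~\ref{thm:main}.

By \cite[Thm.~1.1]{BFMS}, a lattice in $\mathrm{SO}_0(n,1)$ is arithmetic if its quotient contains infinitely many maximal totally geodesic subspaces of finite volume and dimension at least $2$.
Closed hypersurfaces are maximal, so in case (a) this applies to $M$ or to its orientation cover.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:uniform}]
Take $K=M$.
By Theorem~\ref{thm:core}, the space of $g$-hyperplanes is discrete.
Recentering shows that there is $\eta\in(0,1)$ such that $\Delta_x(L,P)\geq2\eta$ for all distinct $g$-hyperplanes $L,P$ and all $x\in L$.

We claim that the number of hyperplanes meeting $\tK$ is bounded over all $C^2$ metrics in some $C^2$-neighborhood of $g$.
If not, there are negatively curved metrics $g_i\to g$, each with at least $i$ such hyperplanes.
By the pigeonhole principle, along a subsequence there are distinct $g_i$-hyperplanes $L_i,P_i$ with normal vectors that converge to a common limit.
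Thus $0<\Delta_{x_i}(L_i,P_i)\to0$ for some $x_i\in L_i$, where $\Delta$ is computed with $g_i$.
Lemma~\ref{lem:deviation}(iii) does not use the H\"older condition, so for large $i$ it provides $y_i\in L_i$ with $\Delta_{y_i}(L_i,P_i)=\eta$.
Recenter at $y_i$.
By \S\ref{sssec:convergence} we obtain $g$-hyperplanes $L,P$ and a point $y\in L$ with $\Delta_y(L,P)=\eta$.
This contradicts the choice of $\eta$.

For metrics in this neighborhood, the proof of Lemma~\ref{lem:discrete} shows that all complete totally geodesic hypersurfaces are closed, and it bounds their number.
Their total volume is at most the sum of the volumes of the sets $L\cap\tK$.
Each such set lies in a ball of $L$ of bounded radius and bounded curvature, so the sum is bounded too.
\end{proof}

\section{Examples and Further Directions}

\subsection{Examples}

\subsubsection{The bound depends on the metric}
In \cite[\S4.1]{FFL} there are negatively curved metrics on a fixed closed manifold with any prescribed positive number of closed totally geodesic hypersurfaces.
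So $N$ in Theorem~\ref{thm:uniform} cannot depend on the manifold alone.
By that theorem, if the number of hypersurfaces tends to infinity along a sequence of metrics, then every negatively curved $C^{2,\alpha}$ metric that is a $C^2$ limit of the sequence has constant curvature.

\subsubsection{Meeting a compact set is not enough}
Perturb the metric of $\bH^n$ inside a small ball, so that the curvature stays negative but is no longer constant.
Every hyperplane that avoids the ball remains totally geodesic, and uncountably many of them pass through any given point far from the ball.
Hence Theorem~\ref{thm:noncompact} fails if the hypersurfaces are only required to meet the compact set.

\subsection{Directions for Future Work}

We have not treated the conjectures of \cite[\S4.2]{FFL} in higher codimension.
There the linearized equation takes values in the normal bundle, and the dimension count in Claim~1 of Proposition~\ref{prop:maximal} no longer produces a sink.

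It is suggested in \cite{FFL} that $C^2$ regularity might suffice.
We use the H\"older condition in an essential way in Lemma~\ref{lem:ell}, where the error $q-1$ has to be integrable along rays, and we do not know whether it can be dropped.

Finally, the analytic argument of \cite{FFL} extends to Anosov geodesic flows and, under additional assumptions, to noncompact manifolds of finite volume.
Our proof uses convexity of distance functions and confinement to a compact set, and it does not give smooth versions of these two extensions.

\begin{thebibliography}{BFMS21}

\bibitem[BFMS21]{BFMS}
U.~Bader, D.~Fisher, N.~Miller, M.~Stover,
\emph{Arithmeticity, superrigidity, and totally geodesic submanifolds},
Ann. of Math. (2) \textbf{193} (2021), 837--861.

\bibitem[Bow95]{Bowditch}
B.~H.~Bowditch,
\emph{Geometrical finiteness with variable negative curvature},
Duke Math. J. \textbf{77} (1995), 229--274.

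\bibitem[CH70]{CH}
E.~Calabi, P.~Hartman,
\emph{On the smoothness of isometries},
Duke Math. J. \textbf{37} (1970), 741--750.

\bibitem[FFL24]{FFL}
S.~Filip, D.~Fisher, B.~Lowe,
\emph{Finiteness of totally geodesic hypersurfaces},
arXiv:2408.03430.

\bibitem[Han26]{Hanson}
N.~Hanson,
\emph{Totally geodesic submanifolds in products of non-positively curved manifolds},
arXiv:2604.01415.

\bibitem[HPW11]{HPW}
C.~He, P.~Petersen, W.~Wylie,
\emph{Warped product rigidity},
arXiv:1110.2455.

\bibitem[LO25]{LeeOh}
M.~Lee, H.~Oh,
\emph{Properness and finiteness of totally geodesic submanifolds in the convex core},
arXiv:2511.09377.

\bibitem[Low26]{Lowe}
B.~Lowe,
\emph{Rigidity of totally geodesic hypersurfaces in negative curvature},
Comment. Math. Helv. \textbf{101} (2026), 239--263.

\bibitem[Mar89]{Margulis}
G.~A.~Margulis,
\emph{Discrete subgroups and ergodic theory},
in: Number theory, trace formulas and discrete groups (Oslo, 1987), Academic Press, 1989, 377--398.

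\bibitem[MRT26]{MRT}
J.~Marshall Reber, I.~Terek,
\emph{Finiteness of totally magnetic hypersurfaces},
SIGMA \textbf{22} (2026), 043.

\bibitem[MMO17]{MMO}
C.~T.~McMullen, A.~Mohammadi, H.~Oh,
\emph{Geodesic planes in hyperbolic 3-manifolds},
Invent. Math. \textbf{209} (2017), 425--461.

\bibitem[Mil26]{Miller}
N.~Miller,
\emph{Arithmeticity, superrigidity, and totally geodesic submanifolds of infinite-volume hyperbolic manifolds},
arXiv:2610.23594.

\bibitem[Rat91]{Ratner}
M.~Ratner,
\emph{Raghunathan's topological conjecture and distributions of unipotent flows},
Duke Math. J. \textbf{63} (1991), 235--280.

\bibitem[Sha91]{Shah}
N.~A.~Shah,
\emph{Closures of totally geodesic immersions in manifolds of constant negative curvature},
in: Group theory from a geometrical viewpoint (Trieste, 1990), World Scientific, 1991, 718--732.

\bibitem[Zeg91]{Zeghib}
A.~Zeghib,
\emph{Laminations et hypersurfaces g\'eod\'esiques des vari\'et\'es hyperboliques},
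Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{24} (1991), 171--188.

\end{thebibliography}

\end{document}
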